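\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\newcommand{\kk}[1]{|#1\rangle\!\rangle}
\newcommand{\reg}[1]{\mathsf{#1}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DU}{\textsc{DistUhlmann}}
\newcommand{\SZK}{\mathsf{avgUnitaryHVSZK}}
\newcommand{\PZK}{\mathsf{avgUnitaryHVPZK}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{Polarizing Uhlmann Transformations to Perfect Fidelity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\parskip 3pt

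\begin{abstract}
Let $\ket C$ and $\ket D$ be bipartite pure states given by circuits. We study the task of acting on one half of $\ket C$ so as to bring it as close to $\ket D$ as Uhlmann's theorem allows. We show that, at every fidelity, this task reduces in polynomial time to perfect instances, in which the two marginals on the other half are exactly equal. When success is measured by the overlap attained, this proves the polarization conjecture of Bostanci, Efron, Metger, Poremba, Qian and Yuen, with fidelity $1$ in place of $1-2^{-\poly(n)}$. It follows that perfect instances form a complete problem for unitary statistical zero knowledge, and that every quantum bit commitment can be made perfectly hiding or perfectly binding. We also show that the conjecture has no black-box proof if one insists on reproducing the canonical Uhlmann isometry.
\end{abstract}

\section{Introduction}\label{sec:intro}

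Let $C$ and $D$ be quantum circuits that prepare pure states $\ket C$ and $\ket D$ on two $n$-qubit registers $\reg B$ and $\reg A$. We are handed the register $\reg B$ of $\ket C$, and wish to produce $\ket D$ without touching $\reg A$. The performance of a channel $\Phi$ on $\reg B$ is its overlap
\begin{align}
\ov(\Phi)\triangleq\bra D(\Phi\otimes\mathrm{id})(\kb CC)\ket D^{1/2}.
\end{align}
By Uhlmann's theorem~\cite{uhl}, the largest possible overlap is the fidelity $F(C,D)\triangleq\|\sqrt\rho\sqrt\sigma\|_1$, where $\rho$ and $\sigma$ are the marginals of the two states on $\reg A$. We call $\Phi$ an \emph{$\epsilon$-solver} for $(C,D)$ if $\ov(\Phi)\ge F(C,D)-\epsilon$, and we call the pair \emph{perfect} if $\rho=\sigma$.

Finding a solver is what one must do to cheat in a quantum commitment, or to play the prover in a quantum interactive proof. Polynomial space always suffices~\cite{my}, while the known general algorithms take exponential time in the worst case~\cite{unwt}. Bostanci, Efron, Metger, Poremba, Qian and Yuen~\cite{bempqy} built a complexity theory around the task. They showed that its restriction to perfect pairs, called $\DU_1$, is complete for $\PZK$, the unitary analogue of perfect zero knowledge. They left open the question of a complete problem for the statistical class $\SZK$. They also conjectured a \emph{polarization lemma}: the problem for pairs of non-negligible fidelity reduces to the problem for pairs of fidelity $1-2^{-\poly(n)}$.

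The model for the conjecture is the polarization lemma for decision problems~\cite{sv,wat}, which combines products with XORs. A transformation, however, must be applied coherently to the single copy at hand. Parallel repetition~\cite{bqsy} strengthens a weak solver, but taking products can only lower the fidelity of a pair. The rigidity theorem of~\cite{bmy} gives a two-round interactive protocol at general fidelity under conditioning assumptions, but not a reduction to high fidelity.

The closest work to ours is on the decision side. Following~\cite{hl}, Liu~\cite{liu} showed that estimating trace distance to inverse-polynomial precision is in $\mathsf{QSZK}$. His reduction also works scale by scale, rescales dimensions by decoupling, and prepares block matrices as states. We share these ingredients with it. Its output is an entropy difference, which determines a number but does not implement a transformation, and its instances are not perfect.

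\subsection{Main Results}

Our main result is that perfect pairs are as hard as arbitrary ones.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given any pair $(C,D)$ and $0<\epsilon<1$, runs in time $\poly(|C|+|D|,1/\epsilon)$ and outputs
\begin{enumerate}
\item perfect pairs $(C_j,D_j)$, $j=0,\ldots,J$, with $J=O(n+\log(1/\epsilon))$;
\item a number $\eta\ge1/\poly(n,1/\epsilon)$;
\item a circuit on $\reg B$ and ancillas, with oracle gates labelled by indices $j$.
\end{enumerate}
If each oracle gate is replaced by an arbitrary $\eta$-solver for the pair named by its label, then the circuit becomes an $\epsilon$-solver for $(C,D)$.
\end{theorem}

The proof occupies Sections~\ref{sec:perfect} and~\ref{sec:general}. Nothing is assumed about the fidelity, ranks or spectra of $\rho$ and $\sigma$. The solvers are used only as channels, with no access to their inverses or purifications. Theorem~\ref{thm:main} has two consequences, which are proved in Section~\ref{sec:connections}.

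\begin{theorem}\label{thm:szk}
$\DU_1$ is complete for $\SZK$ under polynomial-time reductions.
\end{theorem}

Thus the perfect and the statistical class have a complete problem in common. We do not claim that the two classes are equal, since they are not known to be closed under reductions. For comparison, classical $\mathsf{SZK}$ and $\mathsf{PZK}$ are separated by an oracle~\cite{bchtv}.

\begin{theorem}\label{thm:com}
If quantum bit commitments exist, then there are non-interactive quantum bit commitments that are perfectly hiding and computationally binding, and others that are perfectly binding and computationally hiding. In particular, if EFI pairs exist, then there are EFI pairs whose two states have exactly orthogonal supports.
\end{theorem}

The earlier constructions with perfect security that we know of need structured assumptions, such as one-way permutations or injective one-way functions~\cite{dms,hmy}. Theorem~\ref{thm:com} needs only the minimal assumption, and so applies to every post-quantum one-way function.

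One point about the formulation is important. In~\cite{bempqy}, the task is to apply the \emph{canonical} Uhlmann isometry $W$, the polar factor of $\tr_{\reg A}\kb DC$. When the fidelity is negligibly close to $1$, this is the same as attaining the optimal overlap. At lower fidelity it demands more, because $W$ depends on the phases of arbitrarily small amplitudes. Theorem~\ref{thm:main} yields $W$ itself on well-conditioned pairs (Proposition~\ref{prop:rigid}), but not on all pairs. The next result, proved in Section~\ref{sec:canonical}, shows that no black-box argument can.

\begin{theorem}\label{thm:canonical}
Consider the task of applying $W$ to $\ket C$, for pairs with $F(C,D)\ge3/4$.
\begin{enumerate}
\item Performing it with trace-distance error $1/4$ is $\mathsf{PP}$-hard under polynomial-time quantum reductions.
\item For no $\eta>0$ is there a black-box reduction that performs it with error $2/5$ using $\eta$-solvers, even solvers for arbitrary pairs.
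\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{thm:main} starts from an identity. For Hermitian $K$, the matrices $t-iK$ and $t+iK$, read as bipartite states, form a perfect pair, and the unitary that maps the first to the second is the Cayley transform of $K$. We take $K$ to be a sketch of the coefficient matrix of a given state. A solver then lets us apply the Cayley transform of that matrix at any scale $t$, even an exponentially small one, provided that the input has no eigenvalue much larger than $t^2$. A near-optimal Uhlmann transformation is the sign of a related Hermitian matrix. We read off this sign at geometrically decreasing scales, so that whatever reaches a scale is spread thinly enough for the solver at that scale.

\underline{Notation:} Logarithms are to base $2$. The operator, Frobenius and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. We write $|Y|=(Y^\dagger Y)^{1/2}$ and $\sgn(Y)$ for the partial isometry in the polar decomposition $Y=\sgn(Y)|Y|$. The Pauli matrices are $X$ and $Z$. As in~\cite{bempqy}, pairs are given by Clifford+$T$ circuits. Complex conjugates and controlled versions of such circuits, as well as Toffoli gates, have exact Clifford+$T$ implementations with clean ancillas~\cite{gs}. We pad registers with qubits in the state $\ket0$ without further comment.

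\section{Properties of Uhlmann Transformations}\label{sec:properties}

For a matrix $M$, let $\kk M\triangleq\sum_{b,a}M_{ba}\ket b_{\reg B}\ket a_{\reg A}$. Applying $U$ to $\reg B$ maps $\kk M$ to $\kk{UM}$. The marginal of $\kk M$ on $\reg B$ is $MM^\dagger$, and its marginal on $\reg A$ is $(M^\dagger M)^{T}$. Throughout, we write $\ket C=\kk M$ and $\ket D=\kk N$. Then
\begin{align}
F(C,D)=\|NM^\dagger\|_1,\qquad W=\sgn(NM^\dagger),
\end{align}
and the pair is perfect exactly when $M^\dagger M=N^\dagger N$. If $V$ is a Stinespring isometry of $\Phi$, there is a unit vector $\ket e$ of the environment with
\begin{align}
(\bra D\otimes\bra e)\,V\ket C=\ov(\Phi).\label{eq:env}
\end{align}

The following elementary form of rigidity (compare~\cite{bmy}) relates solvers to the canonical isometry.

\begin{proposition}[Rigidity]\label{prop:rigid}
Suppose that $MM^\dagger\le\Lambda|NM^\dagger|$. If $\Phi$ is an $\epsilon$-solver, then $\|V\ket C-(W\ket C)\otimes\ket e\|^2\le2\Lambda\epsilon$.
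\end{proposition}

\begin{proof}
Let $Y=NM^\dagger$ and $\Theta=V-W\otimes\ket e$. Since $|Y|W^\dagger=MN^\dagger$, equation~\eqref{eq:env} gives $\tr(\Theta^\dagger\Theta|Y|)=2F(C,D)-2\ov(\Phi)\le2\epsilon$. The quantity to be bounded is $\tr(\Theta^\dagger\Theta MM^\dagger)$.
\end{proof}

For a perfect pair we have $|NM^\dagger|=MM^\dagger$ and $W\ket C=\ket D$. Solving $\DU_1$ with small error is therefore the same as providing an $\eta$-solver with small $\eta$.

In general the hypothesis of Proposition~\ref{prop:rigid} fails, but it can be enforced by mixing a little of each state into the other. Fix $0<\delta<1/2$ and set
\begin{align}
S\triangleq\frac1{\sqrt2}\begin{pmatrix}M&0\\N&0\end{pmatrix},\qquad G\triangleq SS^\dagger,\qquad
E_0\triangleq\begin{pmatrix}I&0\\0&\delta I\end{pmatrix},\qquad E_1\triangleq\begin{pmatrix}\delta I&0\\0&I\end{pmatrix}.\label{eq:S}
\end{align}
The unit vector $\kk S$ is $(\ket0\ket C+\ket1\ket D)/\sqrt2$ with one padding qubit, so it has an exact circuit. On two qubits together with $\reg B$, define
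\begin{align}
E\triangleq\kb00\otimes E_0+\kb11\otimes E_1,\qquad L\triangleq E\,(X\otimes G)\,E.\label{eq:L}
\end{align}
The matrix $L$ is Hermitian, and $\|L\|\le1$.

\begin{proposition}[Regularization]\label{prop:reg}
There are unit vectors $\psi$ and $\psi'$, within distance $\delta$ of $\ket{00}\ket C$ and $\ket{11}\ket D$ respectively, such that $\langle\psi'|\sgn(L)|\psi\rangle\ge F(C,D)-\delta^2$. Moreover, the marginal of $\psi$ on the register of $L$ is at most $(2/\delta)|L|$.
\end{proposition}

\begin{proof}
Let $M'=\binom{M}{\delta N}$ and $N'=\binom{\delta M}{N}$. Let $\psi$ and $\psi'$ be $\ket0\kk{M'}$ and $\ket1\kk{N'}$, each divided by $\sqrt{1+\delta^2}$. The distance bounds are immediate. With $Y=E_1GE_0$ we have $N'M'^\dagger=2Y$ and $L=\kb10\otimes Y+\kb01\otimes Y^\dagger$. Hence
\begin{align}
(1+\delta^2)\langle\psi'|\sgn(L)|\psi\rangle=\tr\big(\sgn(Y)M'N'^\dagger\big)=\|N'M'^\dagger\|_1\ge\|NM^\dagger\|_1,\nonumber
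\end{align}
because $NM^\dagger$ is a block of $N'M'^\dagger$. This gives the first claim.

Next, $E_0GE_0=E_0E_1^{-1}Y$ is positive semidefinite and $\|E_0E_1^{-1}\|=1/\delta$. Thus $(E_0GE_0)^2\le\delta^{-2}Y^\dagger Y$, and operator monotonicity of the square root gives $E_0GE_0\le|Y|/\delta$. The marginal of $\psi$ is at most $\kb00\otimes2E_0GE_0$, while $|L|=\kb00\otimes|Y|+\kb11\otimes|Y^\dagger|$.
\end{proof}

We will apply $\sgn(L)$ by means of Cayley transforms. For Hermitian $H$ and $t>0$, these are the unitaries
\begin{align}
\Cay_t(H)\triangleq(t+iH)(t-iH)^{-1}=2t(t-iH)^{-1}-I.
\end{align}
For Hermitian $K,H$ and any linear map $\mathcal J$ between their spaces, the resolvent identity reads
\begin{align}
\Cay_t(K)\mathcal J-\mathcal J\Cay_t(H)=2it\,(t-iK)^{-1}(K\mathcal J-\mathcal JH)(t-iH)^{-1}.\label{eq:res}
\end{align}

A \emph{call} to a unitary $U$ applies $U$ or $U^\dagger$ to a register $\reg Q$, controlled on one qubit. The call is \emph{$\lambda$-flat} on a state if the unnormalized component of that state with control bit $1$ has marginal at most $\lambda I$ on $\reg Q$.

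We always replace channels by Stinespring isometries with fresh environments. A circuit \emph{simulates} a gate $U$ on $\psi$ with error $\gamma$ if, run on $\psi$ and fresh ancillas, it outputs a vector within $\gamma$ of $(U\psi)\otimes\ket e$. Here $\ket e$ is a unit vector of the ancillas and environments that does not depend on $\psi$. For isometries $U_i,V_i$ we have
\begin{align}
\|V_q\cdots V_1\psi-U_q\cdots U_1\psi\|\le\sum_{i=1}^q\|(V_i-U_i)U_{i-1}\cdots U_1\psi\|.\label{eq:hybrid}
\end{align}
Simulation errors therefore add up, and flatness has to be checked only on the states of the ideal computation.

\section{Perfect Pairs}\label{sec:perfect}

In this section, $S$ is any $2^m\times2^m$ matrix such that the unit vector $\kk S$ is given by a circuit, and
\begin{align}
H\triangleq\kb01\otimes S+\kb10\otimes S^\dagger.\label{eq:H}
\end{align}
We prove the following.

\begin{theorem}\label{thm:cayley}
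Let $k,\ell$ be positive integers and $t=2^{(\ell-k)/2}$. In time polynomial in $k$, $\ell$ and the size of the circuit for $\kk S$, one can construct a perfect pair and a circuit with one oracle gate, with the following property. If the gate is replaced by any $\eta$-solver for the pair, then the circuit simulates every $\lambda$-flat call to $\Cay_t(H)$ with error at most
\begin{align}
2^{(3-\ell)/2}+2\eta^{1/4}\big(2^{k+2}\lambda+2^{k+1-m}+4\big)^{1/4}.\label{eq:cayerr}
\end{align}
\end{theorem}

\subsection{Sketching a Matrix}

We use the CountSketch matrices of~\cite{ccf}, with signs chosen so that the sketch can be applied as an isometry. For $z\in\mathbb F_2^m$, let $\phi(z)=zz^T\in\mathbb F_2^{m\times m}$.

The sums $\phi(z)+\phi(z')$, over unordered pairs $z\ne z'$, are nonzero and distinct. Indeed, the diagonal of such a sum is $v=z+z'\neq0$, and the sum equals $zv^T+vz^T+vv^T$. If $\{w,w+v\}$ has the same sum, then $(z+w)v^T=v(z+w)^T$, which forces $z+w\in\{0,v\}$.

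For a linear map $h:\mathbb F_2^m\to\mathbb F_2^k$ and $y\in\mathbb F_2^{m\times m}$, let
\begin{align}
\Gamma_{h,y}\triangleq\sum_z(-1)^{y\cdot\phi(z)}\kb{h(z)}{z}.
\end{align}
The isometry $\mathcal J_h\triangleq2^{-m^2/2}\sum_y\ket y\otimes\Gamma_{h,y}$ has an exact circuit. It computes $h(z)$ and the off-diagonal entries of $\phi(z)$ into fresh qubits, and then applies Hadamard gates to all $m^2$ entries of $\phi(z)$, whose diagonal is $z$ itself. In particular, $\EE_y\Gamma_{h,y}^\dagger\Gamma_{h,y}=I$.

A \emph{seed} is a triple $r=(h,y_0,y_1)$. Let $\nu$ be the number of seeds, and let $\EE$ denote the average over them. Define
\begin{align}
\Gamma_r\triangleq\sum_{p=0}^1\kb pp\otimes\Gamma_{h,y_p},\qquad
\mathcal J\triangleq\frac1{\sqrt\nu}\sum_r\ket r\otimes\Gamma_r,\qquad
K\triangleq\sum_r\kb rr\otimes\Gamma_rH\Gamma_r^\dagger.
\end{align}
Then $\mathcal J$ is an isometry with an efficient circuit, and $K$ is a Hermitian matrix of dimension $d_K=\nu2^{k+1}$.

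\begin{proposition}\label{prop:sketch}
We have $\|K\mathcal J-\mathcal JH\|^2\le2^{1-k}$. Furthermore, for any density matrix $\omega\le\lambda I$, the state $\tilde\omega=\nu^{-1}\sum_r\kb rr\otimes\Gamma_r\omega\Gamma_r^\dagger$ satisfies $d_K\tr\tilde\omega^2\le2^{k+1}\lambda+4$.
\end{proposition}

\begin{proof}
Let $\Delta_p=\Gamma_{h,y_p}^\dagger\Gamma_{h,y_p}-I$, so that
\begin{align}
\Delta_p=\sum_{z<z'}\chi_{p,z,z'}\big(\kb z{z'}+\kb{z'}z\big),\qquad
\chi_{p,z,z'}=\mathbf 1\{h(z)=h(z')\}\,(-1)^{y_p\cdot(\phi(z)+\phi(z'))}.\nonumber
\end{align}
The signs are distinct nontrivial characters of $(y_0,y_1)$. The variables $\chi_{p,z,z'}$ are therefore centered and uncorrelated, and each has variance $2^{-k}$. For any vector $v$, this gives
\begin{align}
\EE\|S\Delta_pv\|^2=2^{-k}\sum_{z<z'}\big\|v_{z'}S\ket z+v_zS\ket{z'}\big\|^2\le2^{1-k}\|S\|_2^2\|v\|^2=2^{1-k}\|v\|^2,\label{eq:var}
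\end{align}
and the same bound holds for $S^\dagger$. For $v=\ket0v^{(0)}+\ket1v^{(1)}$,
\begin{align}
\|(K\mathcal J-\mathcal JH)v\|^2=\EE\|\Gamma_{h,y_0}S\Delta_1v^{(1)}\|^2+\EE\|\Gamma_{h,y_1}S^\dagger\Delta_0v^{(0)}\|^2.\nonumber
\end{align}
Averaging the first term over $y_0$, and the second over $y_1$, removes the outer factors $\Gamma$. The first claim now follows from~\eqref{eq:var}.

For the second claim, let $\Delta=\Gamma_r^\dagger\Gamma_r-I$. Since $\EE\Delta=0$,
\begin{align}
d_K\tr\tilde\omega^2=2^{k+1}\EE\tr\big((I+\Delta)\omega(I+\Delta)\omega\big)=2^{k+1}\big(\tr\omega^2+\EE\tr(\Delta\omega\Delta\omega)\big).\nonumber
\end{align}
We have $\tr\omega^2\le\lambda$. Each unordered pair $a=(p,z)$, $b=(p,z')$ contributes $2^{-k}(2\omega_{aa}\omega_{bb}+2\,\mathrm{Re}\,\omega_{ab}^2)\le2^{2-k}\omega_{aa}\omega_{bb}$ to the last expectation. These contributions sum to at most $2^{1-k}$.
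\end{proof}

\subsection{The Pair}

Adjoin an $\ell$-qubit register $u$, and define
\begin{align}
\Psi_\pm\triangleq\frac1{\sqrt{2d_K}}\Big(\kb00_u\otimes I\pm\frac it\,I_u\otimes K\Big).\label{eq:Psi}
\end{align}

\begin{proposition}\label{prop:pair}
The vectors $\kk{\Psi_-}$ and $\kk{\Psi_+}$ are unit vectors with exact polynomial-size circuits, and they form a perfect pair. There is a unitary $U$, block diagonal in $u$ and equal to $\Cay_t(K)$ on the block $u=0$, such that $U\Psi_-=\Psi_+$. Moreover, $\Psi_-\Psi_-^\dagger\ge\kb00_u\otimes I/(2d_K)$.
\end{proposition}

\begin{proof}
The two terms in~\eqref{eq:Psi} commute, so
\begin{align}
\Psi_\pm^\dagger\Psi_\pm=\Psi_\pm\Psi_\pm^\dagger=\frac1{2d_K}\big(\kb00_u\otimes I+t^{-2}I_u\otimes K^2\big).\nonumber
\end{align}
This proves perfectness and the last claim. For $U$, take $\Cay_t(K)$ on the block $u=0$ and $-I$ on all other blocks.

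To prepare the states, split $\Psi_\pm$ into four blocks according to the row bit $p$ and the column bit $p'$. We show that each block is one half of a unit vector with an exact circuit. Putting $p,p'$ in uniform superposition and running these four circuits under their control then gives $\kk{\Psi_\pm}$.

A block with $p=p'$ is one half of $\kb00_u\otimes I/\sqrt{\nu2^k}$, which is a maximally entangled state with padding. Since $t=2^{(\ell-k)/2}$, the block $(0,1)$ is $\pm i/2$ times
\begin{align}
2^{-\ell/2}I_u\otimes\frac1{\sqrt\nu}\sum_r\kb rr\otimes\Gamma_{h,y_0}S\,\Gamma_{h,y_1}^T,\nonumber
\end{align}
where we used that the sketches are real. The first factor is a maximally entangled state. For the second factor, put $h$ in uniform superposition, prepare $\kk S$, and apply $\mathcal J_h$ to each of its halves, which creates $y_0$ and $y_1$. Then place the seed $r$ on the row side and a copy of it on the column side. The block $(1,0)$ is the same, with $y_0,y_1$ exchanged and with $S^\dagger$ in place of $S$. The state $\kk{S^\dagger}$ is obtained by running the conjugate circuit and swapping the two halves.
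\end{proof}

\subsection{Proof of Theorem~\ref{thm:cayley}}

We first simulate the uncontrolled gate $\Cay_t(H)$, on a state whose marginal on $\reg Q$ is $\omega\le\lambda I$. The circuit applies $\mathcal J$, copies the seed into an ancilla, and adjoins $u=0$. It then runs the solver for $(\kk{\Psi_-},\kk{\Psi_+})$ on $u$ and the output of $\mathcal J$. Finally it uncopies the seed and runs the circuit for $\mathcal J$ backwards.

Suppose first that the solver is exactly $U$. The unitary $\Cay_t(K)$ is block diagonal in the seed, so it commutes with the copying. By~\eqref{eq:res} and Proposition~\ref{prop:sketch}, the error is at most
\begin{align}
\|\Cay_t(K)\mathcal J-\mathcal J\Cay_t(H)\|\le\frac2t\,2^{(1-k)/2}=2^{(3-\ell)/2}.\label{eq:err1}
\end{align}

Now let $V$ be a Stinespring isometry of an $\eta$-solver, take $\ket e$ from~\eqref{eq:env}, and put $\Theta=V-U\otimes\ket e$. Then $\tr(\Theta^\dagger\Theta\,\Psi_-\Psi_-^\dagger)\le2\eta$. Let $P$ be the block $u=0$ of $\Theta^\dagger\Theta$. We have $0\le P\le4I$, and Proposition~\ref{prop:pair} gives $\tr P\le4\eta d_K$. Because the seed was copied, the solver's input has marginal $\kb00_u\otimes\tilde\omega$. The squared error from using $V$ instead of $U$ is therefore
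\begin{align}
\tr(P\tilde\omega)\le\big(\tr P^2\cdot\tr\tilde\omega^2\big)^{1/2}\le\big(16\eta\,d_K\tr\tilde\omega^2\big)^{1/2}\le4\big(\eta\,(2^{k+1}\lambda+4)\big)^{1/2}.\label{eq:err2}
\end{align}

To obtain the controlled gate, apply this construction to $\kb11\otimes S$ instead of $S$. Since $\Cay_t(0)=I$, the resulting Cayley transform is $\Cay_t(H)$ controlled on the new qubit. When the control is $0$, we first swap $\reg Q$ with half of a fresh maximally entangled state, and we undo this afterwards. This does not change the ideal action. A positive $2\times2$ block matrix is at most twice its block-diagonal part. For a $\lambda$-flat call, the marginal on the control and $\reg Q$ is thus at most $(2\lambda+2^{-m})I$. Using this value in~\eqref{eq:err2}, taking the square root and adding~\eqref{eq:err1} gives~\eqref{eq:cayerr}.

Inverse calls are covered as well, since $\Cay_t(H)^\dagger=Z\Cay_t(H)Z$, where $Z$ acts on the first qubit in~\eqref{eq:H}.\ \rule{0.5em}{0.5em}

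\section{Pairs of Arbitrary Fidelity}\label{sec:general}

From now on, $S$, $G$, $E$ and $L$ are as in~\eqref{eq:S} and~\eqref{eq:L}, and $H$ is as in~\eqref{eq:H}.

\subsection{Cayley Transforms of $L$}

A unitary \emph{block-encodes} a matrix $A$ if $A$ is its block with all ancillas in the state $\ket0$. We use quantum singular value transformation~\cite{gslw} in the following form. Let $A$ be Hermitian and block-encoded with $O(1)$ ancillas. Let $P$ be an even or odd real polynomial of degree $q$, bounded by $1$ on $[-1,1]$. Then $P(A)$ can be block-encoded with $O(1)$ ancillas, using $O(q)$ calls to the given encoding and $O(q)$ gates on the ancillas. The circuit can be computed to any required precision in polynomial time~\cite{haah}.

\begin{proposition}\label{prop:L}
Let $0<\gamma<1$, $s>0$, $R\ge4/(\delta^2\gamma)$ and $t^2=Rs$. A call to $\Cay_s(L)$ can be simulated on every state with error $\gamma$, by a circuit of size $O(R/\gamma^2)$ whose gates are calls to $\Cay_t(H)$ and gates on $O(1)$ qubits. If the simulated call is $\lambda$-flat, then all calls to $\Cay_t(H)$ are $O(\lambda)$-flat.
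\end{proposition}

\begin{proof}
Let $G_t=t^2G(t^2+G)^{-1}$ and $L_t=E(X\otimes G_t)E$. From $G-G_t=G_tG/t^2$ we get
\begin{align}
L-L_t=t^{-2}\,L_t\,E^{-1}(X\otimes I)E^{-1}L.\nonumber
\end{align}
Substitute this in~\eqref{eq:res}, with $\mathcal J=I$. The matrices $(s-iL_t)^{-1}L_t$ and $L(s-iL)^{-1}$ are contractions, and $\|E^{-1}\|=1/\delta$. Hence
\begin{align}
\|\Cay_s(L)-\Cay_s(L_t)\|\le\frac{2s}{\delta^2t^2}\le\frac\gamma2.\label{eq:trunc}
\end{align}

It remains to simulate $\Cay_s(L_t)$. We have
\begin{align}
\tfrac12I-\tfrac14\Cay_t(H)-\tfrac14\Cay_t(H)^\dagger=H^2(t^2+H^2)^{-1},\nonumber
\end{align}
and the upper left block of this matrix is $G_t/t^2$. The left side is a convex combination of unitaries, and $E$ is a known contraction on two qubits. So $A=L_t/t^2$ has an exact block-encoding with $O(1)$ ancillas and two calls to $\Cay_t(H)$.

Now $\Cay_s(L_t)=f(A)$ for $f(x)=(1+iRx)/(1-iRx)$. The real part of $f$ is even and its imaginary part is odd. Both are bounded by $1$ and are $2R$-Lipschitz. By Jackson's theorem, they are uniformly approximated within $\xi$ by polynomials of degree $O(R/\xi)$ with the same parities and bounds. Averaging the two block-encodings, the second with a phase $i$, gives a block-encoding of a matrix $B$ with $\|B-f(A)/2\|\le\xi$. One round of oblivious amplitude amplification~\cite{bccks} block-encodes $3B-4BB^\dagger B$, which is within $O(\xi)$ of the unitary $f(A)$. This circuit therefore simulates $f(A)$ with error $O(\sqrt\xi)$. Take $\xi$ to be a small constant times $\gamma^2$, and control every gate on the control qubit of the call. Together with~\eqref{eq:trunc}, this gives error $\gamma$. Inverse calls follow from $\Cay_s(L)^\dagger=Z\Cay_s(L)Z$.

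Finally, consider the component in which the control of the simulated call is $1$. Its marginal on $\reg Q$ and the $O(1)$ ancillas is initially at most $\lambda I$. All gates act unitarily on these qubits, so the bound persists. The marginal seen by a call to $\Cay_t(H)$ is obtained by projecting and tracing out $O(1)$ qubits, and so is $O(\lambda)I$.
\end{proof}

\subsection{The Sign of $L$}

We locate each eigenvalue of $L$ among geometrically spaced thresholds, and give up on a bottom cell of small weight. This is a familiar device in classical quantization, see, e.g.,~\cite{bnop}. Testing the thresholds coherently, one after another, is the method of variable-time quantum algorithms~\cite{amb,cks}. Its role here is to keep every call flat.

\begin{proposition}\label{prop:sign}
Let $L$ be a Hermitian contraction on a register $\reg Q$ of dimension $d$, and let $\Lambda\ge1$. Put $s_j=4^{-j}$, and let $J$ be the least integer with $\Lambda ds_J\le\delta^2/4$. There is a circuit of size $\poly(J)$, with $O(J^2)$ calls to $\Cay_{s_0}(L),\ldots,\Cay_{s_J}(L)$, that has the following property. On every state whose marginal on $\reg Q$ is at most $\Lambda|L|$, it simulates $\sgn(L)$ with error $\delta$, and each call to $\Cay_{s_j}(L)$ is $2\Lambda s_j$-flat.
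\end{proposition}

\begin{proof}
On an eigenvector of $L$ with eigenvalue $x$, the Hadamard test for the imaginary part of $\Cay_s(L)$ returns a value $\pm1$ with mean
\begin{align}
g_s(x)=\frac{2sx}{s^2+x^2}.\nonumber
\end{align}
This mean has the sign of $x$, and $|g_s(x)|\ge4/5$ when $s/2\le|x|\le2s$.

The circuit runs stages $j=0,\ldots,J$ coherently. Stage $j$ is \emph{active} if no earlier stage has fired. An active stage performs $w$ tests at scale $s_j$ on fresh qubits. It \emph{fires} if their average has absolute value at least $2/5$, and it then reports the sign of that average. After the last stage, we multiply by the reported sign ($+1$ if there is none) and run all the stages backwards.

By Hoeffding's inequality, an average deviates from its mean by $2/5$ or more with probability at most $\beta=2e^{-2w/25}$. Choose $w=O(J)$ such that $\beta\le\min\{s_J,\delta^2/(8(J+2))\}$.

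If $|x|\ge s_J/2$, then $s_j/2\le|x|\le2s_j$ for some $j\le J$. The probability that $\sgn(x)$ is not reported is then at most $(J+2)\beta$, so the squared error on this eigenspace is at most $4(J+2)\beta\le\delta^2/2$. The eigenvalues with $|x|<s_J/2$ have total weight at most $\Lambda ds_J/2\le\delta^2/8$ in the input, and contribute at most $\delta^2/2$ to the squared error. Distinct eigenspaces remain orthogonal, so the total error is at most $\delta$.

To check flatness, let $\Pi_x$ be the spectral projections of $L$, and let $\psi$ be the input. At a call of stage $j$, the component with control bit $1$ has the form $\sum_x(\Pi_x\psi)\otimes\alpha_x$, for ancilla vectors $\alpha_x$ that do not depend on $\psi$. Here $\|\alpha_x\|^2$ is at most the probability that stage $j$ is active on eigenvalue $x$. This holds in the backward pass too, because the operations between the two passes of stage $j$ leave the recorded outcomes of the earlier stages unchanged. If $|x|>2s_j$, then some earlier stage $i$ has $s_i/2\le|x|\le2s_i$, and so $\|\alpha_x\|^2\le\beta$.

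The marginal of this component on $\reg Q$ is the image of the input marginal under the completely positive map $\omega\mapsto\sum_{x,x'}\langle\alpha_{x'}|\alpha_x\rangle\,\Pi_x\omega\Pi_{x'}$. It is therefore at most the image of $\Lambda|L|$, which is
\begin{align}
\Lambda\sum_x\|\alpha_x\|^2\,|x|\,\Pi_x\le\Lambda\max\{2s_j,\beta\}\,I=2\Lambda s_jI.\nonumber
\end{align}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Choose $\delta$ to be a power of two in $(\epsilon/16,\epsilon/8]$. Apply Proposition~\ref{prop:sign} to the matrix $L$ of~\eqref{eq:L}, with $\Lambda=2/\delta$ and $d=2^{n+2}$. Then $J=O(n+\log(1/\delta))$ and $s_J=\Theta(\delta^32^{-n})$. Let $q_1=O(J^2)$ be the number of calls. On the state $\psi$ of Proposition~\ref{prop:reg}, the circuit simulates $\sgn(L)$ with error $\delta$, and its calls at scale $s_j$ are $(4s_j/\delta)$-flat.

Replace each call by the circuit of Proposition~\ref{prop:L}, with $\gamma=\delta/q_1$ and with $R$ the least admissible power of two. This produces $q_2=\poly(n,1/\delta)$ calls to the unitaries $\Cay_{t_j}(H)$, where $t_j^2=Rs_j$. The calls with index $j$ are $\lambda_j$-flat, with $\lambda_j=O(s_j/\delta)$, when the call that they replace is run on its ideal state.

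Let $\ell$ be the least integer with $2^\ell>R$ and $2^{(3-\ell)/2}\le\delta/(2q_2)$, so that $2^\ell=\poly(n,1/\delta)$. Put $k_j=\ell+2j-\log R\ge1$, so that $t_j=2^{(\ell-k_j)/2}$. Replace each call to $\Cay_{t_j}(H)$ by the circuit of Theorem~\ref{thm:cayley} with parameters $k_j$, $\ell$ and $m=n+1$. This defines the perfect pairs $(C_j,D_j)$. Since $2^{k_j}\le2^\ell/s_j$,
\begin{align}
2^{k_j+2}\lambda_j+2^{k_j+1-m}+4=O(2^\ell/\delta^3)\nonumber
\end{align}
for every $j$. Taking $\eta$ to be a small constant times $\delta^32^{-\ell}(\delta/q_2)^4$ makes~\eqref{eq:cayerr} at most $\delta/q_2$.

We now apply~\eqref{eq:hybrid}, first over the $q_1$ outer calls and then within each of them. The resulting circuit simulates $\sgn(L)$ on $\psi$ with error $\delta+q_1\gamma+q_2(\delta/q_2)=3\delta$. Compiling the gates outside the oracle into Clifford+$T$ gates costs a further $\delta$.

The solver adjoins $\ket{00}$ to $\reg B$, runs this circuit, and discards everything except $\reg B$. Its input is within $\delta$ of $\psi$, and $\ket{11}\ket D$ is within $\delta$ of $\psi'$. By Proposition~\ref{prop:reg}, its overlap is at least $F(C,D)-\delta^2-6\delta\ge F(C,D)-\epsilon$.\ \rule{0.5em}{0.5em}

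\begin{remark}
The pairs $(C_j,D_j)$ are perfect for an algebraic reason, whatever $C$ and $D$ are. The approximations made above affect only the circuit that queries them. We have not tried to optimize the polynomials.
\end{remark}

\section{Connections to Zero Knowledge and Quantum Commitments}\label{sec:connections}

\subsection{A Complete Problem for Unitary Statistical Zero Knowledge}

We recall the definitions of~\cite{bempqy}. A distributional unitary synthesis problem is a family of partial isometries $U_x$, together with pure states $\psi_x$ on an input register and an inaccessible register $\reg R$. To solve it with error $\epsilon$ is to act on the input register so that the joint state is within trace distance $\epsilon$ of the one produced by some channel that extends $U_x$. One problem reduces to another if, for every inverse polynomial $\epsilon$, it can be solved with error $\epsilon$ in polynomial time from any oracle that solves the other with a suitable inverse-polynomial error.

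A problem is in $\SZK$ if, for every inverse polynomial $\epsilon$, there is a polynomial-time verifier, holding the input register, with three properties:
\begin{enumerate}
\item An honest prover is accepted with probability negligibly close to $1$.
\item For any prover accepted with probability at least $1/2$, the output conditioned on acceptance has error at most $\epsilon$.
\item The joint state of $\reg R$, the verifier's workspace and the message register can be prepared in polynomial time with negligible error, both initially and after each round of the honest interaction.
\end{enumerate}
In $\PZK$ the simulation is required to be exact. It is shown in~\cite{bempqy} that $\DU_1\in\PZK$.

\begin{proof}[Proof of Theorem~\ref{thm:szk}]
Membership follows from $\PZK\subseteq\SZK$. For hardness, we play the prover by a sequence of Uhlmann transformations, as in~\cite{kw,bempqy}.

Take a protocol with error $\epsilon/2$ and $m$ rounds. Let the verifier's moves be unitaries $V_1,\ldots,V_{m+1}$ on its workspace $\reg W$ and the message register $\reg M$. Let $\sigma_j$ be the state of $\reg{RWM}$ after the honest prover's $j$th reply, and let $\sigma_0$ be the initial state. Purifying the simulator gives circuits for states $\ket{Q_j}$ on $\reg{RWMP}$ whose marginals are negligibly close to $\sigma_j$. The prover does not act on $\reg{RW}$. Hence the pair $(V_j\ket{Q_{j-1}},\ket{Q_j})$, with $\reg A=\reg{RW}$ and $\reg B=\reg{MP}$, has fidelity negligibly close to $1$.

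Since $\sigma_0$ is pure, $\ket{Q_0}$ is negligibly close to a product of the initial state and a state on $\reg P$. The reduction prepares its own copy of $\ket{Q_0}$ and keeps only $\reg P$. Together with the true input, this gives a state negligibly close to $\ket{Q_0}$. For $j=1,\ldots,m$, the reduction applies $V_j$ and then the $\epsilon'$-solver of Theorem~\ref{thm:main} for the $j$th pair. The final state is within trace distance $m\sqrt{2\epsilon'}$ of $\ket{Q_m}$, up to a negligible term. The reduction applies $V_{m+1}$ and returns the verifier's output register. By the first two properties, the error is at most $\epsilon$ for $\epsilon'=(\epsilon/8m)^2$ and all long enough $x$.
\end{proof}

\subsection{Commitments with Perfect Security}

A canonical quantum bit commitment is a uniform family of pairs $(C,D)$, indexed by a security parameter $\kappa$. The sender commits by preparing $\ket C$ or $\ket D$ and sending $\reg A$, and opens by sending $\reg B$. The scheme is statistically hiding if the two marginals on $\reg A$ are negligibly close, and perfectly hiding if they are equal. It is computationally binding if every efficient channel on $\reg B$, possibly with quantum advice, has negligible overlap. It is perfectly binding if the two marginals have orthogonal supports. An EFI pair consists of two efficiently preparable states that are statistically far and computationally indistinguishable.

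We use three known facts.
\begin{enumerate}
\item Quantum commitments, EFI pairs, and statistically hiding, computationally binding canonical commitments exist under the same assumptions~\cite{yan,bcq}.
\item Suppose that every efficient channel has squared overlap at most $1-1/p(\kappa)$ for all large $\kappa$, where $p$ is a polynomial. Then the $\kappa p(\kappa)$-fold product of the scheme is computationally binding~\cite{bqsy}.
\item If $(C,D)$ is computationally binding, then the marginals of $(\ket0\ket C\pm\ket1\ket D)/\sqrt2$ on the first qubit and $\reg B$ are computationally indistinguishable~\cite{hmy}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:com}]
By the first fact, take a statistically hiding, computationally binding scheme $(C,D)$. Apply Theorem~\ref{thm:main} with $\epsilon=1/4$, and let $(C^*,D^*)$ be the tensor product of the pairs $(C_j,D_j)$. This is a uniform family of perfect pairs.

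Suppose that an efficient channel has overlap at least $1-\eta$ on $(C^*,D^*)$ for infinitely many $\kappa$. By preparing the other factors ourselves, we turn it into an efficient $\eta$-solver for each $(C_j,D_j)$. Theorem~\ref{thm:main}, with a fresh copy of the advice for each query, then gives an efficient channel with overlap at least $3/4-o(1)$ on $(C,D)$ for these $\kappa$. This contradicts binding. By the second fact, a polynomial tensor power of $(C^*,D^*)$ is computationally binding. It is still a perfect pair, so it is perfectly hiding.

Write the states of this last scheme as $\kk M$ and $\kk N$, and let $S_\pm=\frac1{\sqrt2}\binom{M}{\pm N}$. By the third fact, $S_+S_+^\dagger$ and $S_-S_-^\dagger$ are computationally indistinguishable. Their supports are orthogonal, because $S_+^\dagger S_-=(M^\dagger M-N^\dagger N)/2=0$. They form the required EFI pair. Committing with $\kk{S_\pm}$ and sending the row register gives the perfectly binding scheme.
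\end{proof}

\subsection{On the Canonical Isometry}\label{sec:canonical}

By a \emph{black-box reduction} we mean a fixed finite circuit with oracle gates, each labelled by a pair of circuits. The reduction and the labels may use $C$ and $D$ only as gates, including their inverses, conjugates and controlled versions. It must succeed for every choice of $\eta$-solvers for the labels.

\begin{proof}[Proof of Theorem~\ref{thm:canonical}]
For a unit vector $\varphi$ such that $a=\langle0|\varphi\rangle$ is real and nonzero, let
\begin{align}
\ket C=\frac12\sum_{i=0}^3\ket i_{\reg B}\ket{i,0}_{\reg A},\qquad
\ket D=\frac12\ket0_{\reg B}\ket{0,\varphi}_{\reg A}+\frac12\sum_{i=1}^3\ket i_{\reg B}\ket{i,0}_{\reg A}.\nonumber
\end{align}
Then $NM^\dagger=\mathrm{diag}(a,1,1,1)/4$. So $F(C,D)\ge3/4$ and $W=\mathrm{diag}(\sgn(a),1,1,1)$. If $a>0$, then $W\ket C=\ket C$. If $a<0$, then $\bra CW\ket C=1/2$.

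For the first claim, let $f$ be a Boolean circuit on $b$ bits. Let $\varphi$ be obtained from $\ket{0^b}$ by Hadamard gates, the phase $(-1)^f$, and Hadamard gates again. Then $a=2^{-b}\sum_z(-1)^{f(z)}$, and deciding its sign under the promise $a\ne0$ is $\mathsf{PP}$-complete. After applying $W$ with error $1/4$, the projection onto $\ket C$ succeeds with probability at least $3/4$ if $a>0$, and at most $1/2$ if $a<0$.

For the second claim, take $\varphi_\pm=\pm a\ket0+\sqrt{1-a^2}\ket1$ with $a>0$. Let $D_\pm$ consist of $C$ followed by the corresponding controlled rotation, so that $\|D_+-D_-\|\le2a$. Let $q$ be the total number of uses of $D$ in the reduction and its labels. Answer every oracle gate by an optimal unitary for its label, as computed with $D_+$. Passing to $D_-$ moves each state of each label by at most $2qa$. The same unitaries are therefore $8qa$-solvers in the case of $D_-$, which is admissible once $a\le\eta/(8q)$. With these answers, the two outputs of the reduction are within trace distance $2qa$ of each other. The two required outputs are at trace distance $\sqrt3/2>4/5$. For small enough $a$, one of the two errors exceeds $2/5$.
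\end{proof}

On a pair whose fidelity is negligibly close to $1$, both an $\eta$-solver and a unitary extension of $W$ produce a state close to $\ket D$. The former thus implements the canonical transformation with error $O(\sqrt\eta)$, up to a negligible term. The second claim therefore rules out a black-box polarization lemma for the canonical isometry without a conditioning assumption. Under the assumption $MM^\dagger\le\poly(n)\,|NM^\dagger|$, Theorem~\ref{thm:main} and Proposition~\ref{prop:rigid} provide one.

\end{document}
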